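\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hl}{h_{\mathrm{lin}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of a sharp restriction theorem]{A short proof of the sharp $L^p$-$L^2$ Fourier restriction theorem for hypersurfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Ikromov and M\"uller on the sharp range of $L^p$-$L^2$ Fourier restriction, endpoint included, for finite type hypersurfaces in $\R^3$ which admit no adapted linear coordinates. The proof does not need their Condition (R), so it applies to all smooth hypersurfaces of this kind.
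\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Consider a smooth hypersurface $S\subset\R^3$ and a measure $d\mu=\rho\,d\sigma$, where $d\sigma$ is the surface measure and $0\le\rho\in C_0^\infty(S)$. We ask for which exponents $p$ one has
\begin{equation}\label{rest}
\Big(\int_S|\widehat f|^2\,d\mu\Big)^{1/2}\le C_p\|f\|_{L^p(\R^3)},\qquad f\in\mathcal S(\R^3).
\end{equation}
The question is local and affinely invariant. We therefore take $S$ to be the graph of a smooth real function $\phi$ near $0\in\R^2$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. We assume that $\phi$ is of finite type, which means that its Taylor series at $0$ is not zero.

For non-vanishing Gaussian curvature the answer is the theorem of Stein and Tomas \cite{tomas,stein}. Greenleaf \cite{greenleaf} derived \eqref{rest} from the decay of $\widehat\mu$, and Magyar \cite{magyar} related the problem to Newton polyhedra. Ikromov and M\"uller found the sharp range in \cite{IM-uniform} when some linear coordinate system is adapted to $\phi$. The remaining case is much harder, since the decay of $\widehat\mu$ no longer gives the right exponent. They settled it in the two articles \cite{IM1,IM2}, which became the monograph \cite{IM-book}, under a factorization hypothesis called Condition (R). This hypothesis holds for analytic $\phi$. The present article gives a new proof in this case.

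\subsection{Basic notions, and statement of the theorem}

Let $F$ be smooth and of finite type, with Taylor series $\sum c_\al x^\al$, and put $\T(F):=\{\al:c_\al\ne0\}$. The {\it Newton polyhedron} $\N(F)$ is the convex hull of $\T(F)+[0,\infty)^2$ in the $(t_1,t_2)$-plane. For $a>0$ put
\[
\nu_F(a):=\min_{\al\in\T(F)}(\al_1+a\al_2),\qquad F_{[a]}(x):=\sum_{\al_1+a\al_2=\nu_F(a)}c_\al x^\al .
\]
We call $F_{[a]}$ the {\it $a$-principal part} of $F$. The function $\nu_F$ is concave and piecewise linear. Its right derivative at $a$ is the order of vanishing of $F_{[a]}(1,\cdot)$ at $0$. The {\it Newton distance} $d(F)$ is defined by $(d(F),d(F))\in\pa\N(F)$, that is,
\[
d(F)=\sup_{a>0}\frac{\nu_F(a)}{1+a}.
\]
For a smooth real function $\ga$ with $\ga(0)=0$ we write $F^\ga(x,y):=F(x,\ga(x)+y)$. If $\tilde\ga(x)=\ga(x)+bx^e+O(x^{e+1})$, then substitution in the Taylor series gives
\begin{equation}\label{shear}
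F^{\tilde\ga}_{[a]}=F^\ga_{[a]}\quad(a<e),\qquad F^{\tilde\ga}_{[e]}(x,y)=F^\ga_{[e]}(x,y+bx^e).
\end{equation}

The {\it height} $h=h(\phi)$ is the supremum of the Newton distances of $\phi$ in all smooth local coordinate systems at $0$. The {\it linear height} $\hl(\phi)$ is the supremum over the linear ones. A coordinate system is {\it adapted} if its Newton distance is $h$, and a linear one is {\it linearly adapted} if its Newton distance is $\hl(\phi)$. We write $d:=d(\phi)$.

The definition of the critical exponent rests on the following result. It is due to Varchenko \cite{varchenko} for analytic functions and is proved for smooth ones in \cite[Corollaries 2.3 and 4.3, Theorem 5.1]{IM-ada}.

\begin{thm}\label{adapted}
Suppose that the coordinates $x$ are not adapted to $\phi$. After interchanging $x_1$ and $x_2$ if necessary, the following hold.
\begin{itemize}
\item[(a)] The point $(d,d)$ is interior to a compact edge of $\N(\phi)$, which lies on a line $t_1+mt_2=(m+1)d$ with $m$ a positive integer.
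\item[(b)] We have $\phi_\pr:=\phi_{[m]}=(x_2-cx_1^m)^BQ(x)$, where $c\in\R\setminus\{0\}$, $B>d$ is an integer, and $Q$ is a polynomial with $Q(1,c)\ne0$.
\item[(c)] There is a smooth real function $\psi(x_1)=cx_1^m+O(x_1^{m+1})$ such that the coordinates $(x_1,x_2-\psi(x_1))$ are adapted.
\end{itemize}
\end{thm}

From now on the coordinates $x$ are linearly adapted but not adapted, so that $d=\hl(\phi)$. Then $m\ge2$, because for $m=1$ the linear shear $x_2\mapsto x_2-cx_1$ would increase the Newton distance. We fix any $\psi$ as in (c), for instance the principal root jet used in \cite{IM1}.

Take the edges of $\N(\phi^\psi)$ which are less steep than the edge in (a), including the horizontal one. Let the lines containing them meet the line $t_2=t_1+m+1$ at the heights $h_l+1$. The {\it restriction height} $h^r=h^r(\phi)$ of \cite{IM1} is the maximum of $d$ and these numbers $h_l$. Equivalently,
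\begin{equation}\label{hr}
h^r+1=\sup_{a\ge m}\frac{\nu_{\phi^\psi}(a)+m+1}{1+a}.
\end{equation}
Indeed, the quotient is the height at which the supporting line $t_1+at_2=\nu_{\phi^\psi}(a)$ meets the line $t_2=t_1+m+1$. It equals $d+1$ at $a=m$, and it is monotone on each interval where $\nu_{\phi^\psi}$ is linear.

\begin{thm}\label{main}
Let $\phi$ be smooth and of finite type, in coordinates which are linearly adapted but not adapted. Then the origin has a neighborhood $U\subset S$ such that \eqref{rest} holds for every $0\le\rho\in C_0^\infty(U)$ and every $p\ge1$ with
\[
p'\ge q:=2h^r(\phi)+2 .
\]
If $\rho(0)\ne0$, this condition on $p$ is also necessary.
\end{thm}

This contains Theorems 1.4, 1.7 and 1.8 of \cite{IM1}, including the cases completed in \cite{IM2}. Condition (R) is not assumed. In particular, the range of $p$ does not change when a flat function is added to $\phi$.

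\subsection{The method, and related work}

Near the curve $x_2=cx_1^m$ the rescaled pieces of $S$ have the form
\[
(x,\ \ga(x)+\delta y,\ \Phi(x,y)),\qquad|\ga''|\sim1,\quad|y|\le w .
\]
Such a piece is a linear image of the surface $(x,\ga(x),y,\Phi(x,y))$ in $\R^4$. For that surface one can apply the restriction theorem for plane curves twice, once in $x$ and once in $y$. The extra variable is then removed by Bernstein's inequality, which gains a power of $w$. This gives Lemma \ref{strip}, our main new step. It has no loss, and it requires nothing about the dependence of $\Phi$ on $x$. With it we can do without the frequency decompositions, the analysis near Airy cones and the complex interpolation arguments which make up most of \cite{IM1,IM2}.

We keep several ideas of \cite{IM1}: the rescaling combined with Littlewood--Paley theory, the separation of a neighborhood of the principal root, the distinction between $d<2$ and $d\ge2$, the use of torsion where a pure power of $x_1$ dominates, and the Knapp examples. No result of \cite{IM-uniform,IM1,IM2,IM-book} is used in the proof.

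The closest other work is the recent preprint of W.~Li, H.~Wang and H.~Wang \cite{LWW}, which takes up a question of M\"uller on flat perturbations. They prove \eqref{rest} in the open range $p'>q$ for flat perturbations of $x_1^ka(x)(x_2-\psi(x_1))^n$, where $a(0)\neq0$ and $k<n$. Our Proposition \ref{fold} is the endpoint version of their Proposition 2.1. The decomposition around the zero curve of $\pa_y^{n-1}\Phi$ and the estimate in $y$ appear there already; in the variable $x$ they use Bourgain--Demeter decoupling, which loses the endpoint. Similarly, Section \ref{small} reaches the endpoint $14/3$ of an estimate which they prove by a bilinear argument. The idea of cutting level sets of the Hessian determinant into parallelograms, used in that section, occurs in work of J.~Li \cite{li}. Passing from slices of a surface to the surface by Minkowski's inequality is standard; see for instance \cite{nicola}.

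\subsection{Organization of the article}

Section \ref{prelim} collects classical tools, and Section \ref{strips} contains the estimates for curved strips. In Section \ref{away} we reduce matters to a neighborhood of the principal root. This neighborhood is treated in Section \ref{small} when $\hl(\phi)<2$, and in Sections \ref{prep} and \ref{large} when $\hl(\phi)\ge2$. Necessity is shown in Section \ref{necessary}.

\medskip
{\bf Conventions:} Constants implied by $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $\phi$ and on fixed exponents and parameters, but never on the scales $\ell$ and $w$. Convergence of smooth functions means locally uniform convergence of all derivatives.

\section{Preliminaries: Extension operators, and classical estimates}\label{prelim}

For a smooth map $\Gamma$ into $\R^3$, a bounded set $A\subset\R^2$ and $g\in L^2(A)$, put
\[
E_\Gamma g(\xi):=\int_Ae^{i\xi\cdot\Gamma(x)}g(x)\,dx,\qquad
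R_s(\Gamma,A):=\sup_{\|g\|_{L^2(A)}=1}\int_{\R^3}|E_\Gamma g|^s\,d\xi .
\]
If $\Gamma(x)=(x,F(x))$, we write $R_s(F,A)$. The quantity $R_s^{1/s}$ is monotone and subadditive in $A$. H\"older's inequality and the bound $\|E_\Gamma g\|_\infty\le|A|^{1/2}\|g\|_2$ give
\begin{equation}\label{holder}
R_{\theta r+(1-\theta)s}\le R_r^\theta R_s^{1-\theta}\quad(0\le\theta\le1),\qquad
R_s\le|A|^{(s-r)/2}R_r\quad(s\ge r).
\end{equation}
So a bound on a fixed set persists when the exponent is increased. By duality, the sufficiency part of Theorem \ref{main} follows once $R_q(\phi,V)<\infty$ for some neighborhood $V$ of $0$.

If $T$ is a change of variables whose Jacobian has constant modulus $J$, and $M$ is an affine bijection of $\R^3$, then
\begin{equation}\label{scaling}
R_s(\Gamma,T(A))=J^{s/2}\,|\det M|^{-1}R_s(M^{-1}\circ\Gamma\circ T,A).
\end{equation}
For $\mathbf s=(s_1,s_2,s_3)$ we denote by $\|\cdot\|_{\mathbf s}$ the norm of $L^{s_3}_{\xi_3}L^{s_2}_{\xi_2}L^{s_1}_{\xi_1}$, with $\xi_1$ innermost.

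We use the method of stationary phase and the following van der Corput estimates \cite[Chapter VIII, \S\S1.2, 2.2]{stein}.

\begin{lemma}\label{corput}
Let $f$ be smooth and real.
\begin{itemize}
\item[(a)] Let $|f^{(k)}|\ge\la$ on an interval $J$, where $k\ge2$, or $k=1$ and $f'$ is monotone. Then $|\int_Je^{if}\chi|\le C_k\la^{-1/k}(\|\chi\|_{L^\infty(J)}+\|\chi'\|_{L^1(J)})$.
\item[(b)] Let $\chi\in C_0^\infty(\R^2)$, and let $|\pa^\al f|\ge c_0>0$ on its support, where $|\al|=k\ge1$. Then $|\int e^{itf}\chi|\le C|t|^{-1/k}$, where $C$ depends only on $k,\chi,c_0$ and a bound for the $C^{k+1}$-norm of $f$ on a fixed neighborhood of that support.
\end{itemize}
\end{lemma}

The next lemma is the usual $TT^*$ argument \cite{greenleaf,GV}.

\begin{lemma}\label{TT}
Let $0\le\chi\le1$ be measurable with bounded support in $\R^n$, let $\Phi$ be real, and suppose that
\[
\Big|\int e^{i(\eta\cdot x+t\Phi(x))}\chi(x)\,dx\Big|\le(\Lambda|t|)^{-\kappa}\qquad\text{for all }\eta\in\R^n,\ t\neq0 .
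\]
Let $2<r,s<\infty$ and $1/r=\kappa(1/2-1/s)$. If $g$ vanishes outside $\{\chi=1\}$, then
\[
\Big\|\int e^{i(\eta\cdot x+t\Phi(x))}g(x)\,dx\Big\|_{L^r_tL^s_\eta}\le C_{n,r,s}\,\Lambda^{-1/r}\|g\|_2 .
\]
In particular, $R_{2+2/\kappa}(\Phi,\{\chi=1\})\le C_\kappa\Lambda^{-1}$ when $n=2$.
\end{lemma}

\begin{proof}
Put $U_tg(\eta):=\int e^{i(\eta\cdot x+t\Phi)}g\chi^{1/2}\,dx$. The operator $U_tU_{t'}^*$ is uniformly bounded on $L^2$, and its norm from $L^1$ to $L^\infty$ is at most $(\Lambda|t-t'|)^{-\kappa}$. Hence its norm from $L^{s'}$ to $L^s$ is $O((\Lambda|t-t'|)^{-2/r})$. Now apply the Hardy--Littlewood--Sobolev inequality in $t$.
\end{proof}

For example, let $V$ be a disc of radius at most $1$, let $\omega$ be a unit vector, and let $k\ge2$. Applying Lemma \ref{corput}(a) on the chords parallel to $\omega$, we find that
\begin{equation}\label{slice}
|\pa_\omega^kF|\ge\Lambda\ \text{ on }V\quad\Longrightarrow\quad R_{2k+2}(F,V)\le C_k\Lambda^{-1}.
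\end{equation}

We also need one case of the argument of Tomas \cite{tomas}; see \cite{mockenhaupt} for general measures.

\begin{lemma}\label{tomaslemma}
Let $\mu$ be a positive measure on $\R^3$ with $|\widehat\mu(\xi)|\le C_0(1+|\xi|)^{-1/3}$, and suppose that each ball of radius $r$ has measure at most $C_0r$. Then $\|\widehat{g\,d\mu}\|_{15}\le C\|g\|_{L^2(\mu)}$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Cut $\widehat\mu$ smoothly into dyadic pieces supported where $1+|\xi|\sim\la$. Convolution with such a piece has norm $O(\la^{-1/3})$ from $L^1$ to $L^\infty$. By the bound for balls it has norm $O(\la^2)$ on $L^2$. Its norm from $L^{15/14}$ to $L^{15}$ is therefore $O(\la^{-13/45+4/15})=O(\la^{-1/45})$, which is summable.
\end{proof}

To sum at the endpoint we use a familiar almost orthogonality argument.

\begin{lemma}\label{sum}
Let $r>2$, and let $A_j$, $j\in\mathbb Z$, be disjoint subsets of a bounded set. Put $\la_j:=\la2^{\epsilon j}$, where $\la>0$ and $\epsilon\ne0$. Assume one of the following.
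\begin{itemize}
\item[(a)] There are $\mathbf s^+,\mathbf s^-$ with $1/s_i^++1/s_i^-=2/r$ for $i=1,2,3$, such that $\|E_\Gamma g\|_{\mathbf s^\pm}\lesssim\la_j^{\pm1}\|g\|_2$ for all $j$ and all $g\in L^2(A_j)$.
\item[(b)] For each $s$ in a neighborhood of $r$ we have $R_s(\Gamma,A_j)\lesssim\la_j^{s-r}$ for all $j$.
\end{itemize}
Then $R_r(\Gamma,\bigcup_jA_j)\lesssim1$, uniformly in $\la$.
\end{lemma}

\begin{proof}
Taking $1/s=1/r\mp t$ with small $t>0$ reduces (b) to (a), with $\la_j^{rt}$ in place of $\la_j$. In case (a) put $g_j:=g1_{A_j}$. By H\"older's inequality and the symmetry in $j,k$,
\[
\|E_\Gamma g_j\,E_\Gamma g_k\|_{r/2}\lesssim2^{-|\epsilon||j-k|}\|g_j\|_2\|g_k\|_2 .
\]
Summing over $j$ and $k$, we get $\|E_\Gamma g\|_r^2\lesssim\sum_j\|g_j\|_2^2$.
\end{proof}

\section{Restriction estimates over curved strips}\label{strips}

In this section
\begin{equation}\label{ribbon}
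\Gamma(x,y)=(x,\ \ga(x)+\delta y,\ \Phi(x,y)),
\end{equation}
where $\delta\in\R$, the variable $x$ runs through an interval $I$ of length at most $1$, and $|\ga''|\ge c_0>0$ on $I$.

\begin{lemma}\label{strip}
Let $J\subset[-w,w]$ be an interval, and let $|\pa_y^k\Phi|\ge\Lambda$ on $I\times J$, where $k\ge2$. Suppose that $s_1,s_2,s_3\in(2,\infty)$ satisfy
\[
\frac1{s_1}+\frac2{s_2}\le\frac12,\qquad\frac1{s_2}+\frac k{s_3}=\frac12 .
\]
Then
\[
\|E_\Gamma g\|_{\mathbf s}\le C\,w^{1/s_2}\Lambda^{-1/s_3}\|g\|_2,\qquad g\in L^2(I\times J),
\]
where $C$ depends only on $c_0$, $k$ and $\mathbf s$. In particular, $R_6(\Gamma,I\times J)\lesssim w/\Lambda$ if $k=2$.
\end{lemma}

\begin{proof}
Introduce a fourth variable $\eta$, and put
\begin{align*}
F(x,\eta,\xi_3)&:=\int_Je^{i(\eta y+\xi_3\Phi(x,y))}g(x,y)\,dy,\\
G(\xi_1,\xi_2,\eta,\xi_3)&:=\int_Ie^{i(\xi_1x+\xi_2\ga(x))}F(x,\eta,\xi_3)\,dx .
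\end{align*}
Then $E_\Gamma g(\xi)=G(\xi_1,\xi_2,\delta\xi_2,\xi_3)$.

As a function of $\eta$, $G$ has its spectrum in $[-w,w]$. So it is reproduced by convolution in $\eta$ with $w\beta(w\,\cdot)$, for a fixed Schwartz function $\beta$. By the inequalities of Minkowski and H\"older,
\begin{equation}\label{one}
\|E_\Gamma g\|_{L^{s_1}_{\xi_1}}\lesssim w^{1/s_2}\|G\|_{L^{s_2}_\eta L^{s_1}_{\xi_1}}\qquad\text{for all }\xi_2,\xi_3 .
\end{equation}
Lemmas \ref{corput}(a) and \ref{TT}, applied to $\ga$ with $\kappa=1/2$, give
\begin{equation}\label{two}
\|G\|_{L^{s_2}_{\xi_2}L^{s_1}_{\xi_1}}\lesssim\|F\|_{L^2_x}\qquad\text{for all }\eta,\xi_3
\end{equation}
when $1/s_1+2/s_2=1/2$. Since $|I|\le1$, Bernstein's inequality in $\xi_1$ extends this to larger $s_1$. The same lemmas, applied to $\Phi(x,\cdot)$ with $\kappa=1/k$, give
\begin{equation}\label{three}
\|F\|_{L^{s_3}_{\xi_3}L^{s_2}_\eta}\lesssim\Lambda^{-1/s_3}\|g\|_{L^2_y}\qquad\text{for almost all }x .
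\end{equation}

Take the $L^{s_2}_{\xi_2}$-norm of \eqref{one}, interchange the integrations in $\xi_2$ and $\eta$, and use \eqref{two}. Then take the $L^{s_3}_{\xi_3}$-norm. With Minkowski's inequality this yields
\[
\|E_\Gamma g\|_{\mathbf s}\lesssim w^{1/s_2}\|F\|_{L^{s_3}_{\xi_3}L^{s_2}_\eta L^2_x}\le w^{1/s_2}\|F\|_{L^2_xL^{s_3}_{\xi_3}L^{s_2}_\eta},
\]
and \eqref{three} finishes the proof.
\end{proof}

\begin{prop}\label{fold}
Let $n\ge3$, and let $|\pa_y^{n-1}\Phi(x,y)|\ge c_0|y|$ on $I\times[-\ve,\ve]$. Then $R_{2n}(\Gamma,I\times[-\ve,\ve])\le C$, where $C$ depends only on $n$ and $c_0$.
\end{prop}

\begin{proof}
By symmetry we may suppose that $y>0$. For $w=2^{-j}\ve$, $j\ge0$, apply Lemma \ref{strip} with $J=(w/2,w]$, $k=n-1$, $\Lambda=c_0w/2$ and
\[
\frac1{s_1}=\frac1{2n}+2kt,\qquad\frac1{s_2}=\frac1{2n}-kt,\qquad\frac1{s_3}=\frac1{2n}+t .
\]
Since $n\ge3$, these exponents are allowed for all small $t$ of either sign. The resulting bound is $Cw^{-nt}$, so Lemma \ref{sum}(a) applies with $r=2n$.
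\end{proof}

\begin{cor}\label{stable}
Let $\Gamma_i=(x,\ga_i(x)+\delta_iy,\Phi_i(x,y))$, $i\ge1$, be smooth on a fixed neighborhood of a point $v$. Suppose that
\[
\delta_i\to0,\qquad\ga_i\to\ga_\infty\ \text{ with }\ga_\infty''(v_1)\ne0,\qquad\pa_y^2\Phi_i\to P,
\]
and that $P(v_1,\cdot)$ vanishes at $v_2$ to order exactly $n-2\ge0$. Then $v$ has a neighborhood $V$ such that $\limsup_iR_s(\Gamma_i,V)<\infty$ for all $s\ge\max\{6,2n\}$.
\end{cor}

\begin{proof}
For $n=2$ use Lemma \ref{strip}. Let $n\ge3$. Then $\pa_y^{n-3}P(v_1,\cdot)$ has a simple zero at $v_2$. By the implicit function theorem, for large $i$ the function $\pa_y^{n-1}\Phi_i$ vanishes on a curve $y=Y_i(x)$ over a fixed interval $I$ around $v_1$, where $Y_i\to Y$ and $Y(v_1)=v_2$. Moreover $|\pa_y^{n-1}\Phi_i(x,Y_i(x)+y)|\gtrsim|y|$ for $|y|\le\ve$, with $\ve>0$ fixed. The substitution $y\mapsto Y_i(x)+y$ preserves the form \eqref{ribbon} and replaces $\ga_i$ by $\ga_i+\delta_iY_i$, which still tends to $\ga_\infty$. Now apply Proposition \ref{fold}.
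\end{proof}

\section{Reduction to a neighborhood of the principal root}\label{away}

We begin the proof of Theorem \ref{main}. Since $\phi$ vanishes to second order, $d\ge1$ and hence $B\ge2$. If $x_1$ and $x_2$ are given the weights $1$ and $m$, the polynomial $Q$ in Theorem \ref{adapted} is homogeneous of degree $(m+1)d-mB\ge0$. As $m\ge2$, it follows that
\begin{equation}\label{Bd}
d<B\le\frac{3d}2,\qquad q\ge2d+2\ge\frac{4B}3+2 .
\end{equation}
Thus $d<2$ if and only if $B=2$. In that case $Q$ has weighted degree less than $2$, so
\begin{equation}\label{AD}
\phi_\pr(x)=b\,x_1^j(x_2-cx_1^m)^2,\qquad b\ne0,\quad j\in\{0,1\},\quad d=\frac{2m+j}{m+1}.
\end{equation}

For $0<\ell\le1$ put $T_\ell x:=(\ell x_1,\ell^mx_2)$ and $\vp_\ell:=\ell^{-(m+1)d}\phi\circ T_\ell$. Then $\vp_\ell\to\phi_\pr$ as $\ell\to0$. By \eqref{scaling} and \eqref{Bd},
\begin{equation}\label{top}
R_q(\phi,T_\ell V)=\ell^{(m+1)(q/2-1-d)}R_q(\vp_\ell,V)\le R_q(\vp_\ell,V).
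\end{equation}

\begin{prop}\label{outside}
Every point $v$ with $v_2\ne cv_1^m$ has a neighborhood $V$ such that $\limsup_{\ell\to0}R_q(\vp_\ell,V)<\infty$.
\end{prop}

\begin{proof}
{\bf 1. Case: $d\ge2$.} By \eqref{slice} it is enough to find a directional derivative $\pa_\omega^k\phi_\pr(v)\ne0$ with $2\le k\le d$. If $D^2\phi_\pr(v)\ne0$, take $k=2$. Otherwise Euler's identity for weighted homogeneous polynomials shows that $\nabla\phi_\pr(v)=0$, and then that $\phi_\pr(v)=0$. So $\phi_\pr$ vanishes at $v$ to some order $k\ge3$. The same is true of $Q$, whence $k\le\deg Q\le(m+1)d-mB<d$.

\smallskip
{\bf 2. Case: $d<2$.} Let $\chi$ be a smooth cut-off function with small support which equals $1$ near $v$. By Lemma \ref{TT} it is enough to show that
\begin{equation}\label{decay}
\Big|\int e^{it(\vp_\ell(x)-\zeta\cdot x)}\chi(x)\,dx\Big|\lesssim|t|^{-1/d},\qquad\zeta\in\R^2,\ |t|\ge1 .
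\end{equation}
We use \eqref{AD}. If $j=1$ and $v_1=0$, then $\det D^2\phi_\pr(v)=-4b^2v_2^2\ne0$, and stationary phase gives the bound $O(|t|^{-1})$.

In all other cases $\pa_2\phi_\pr(v)\ne0$ and $\pa_2^2\phi_\pr(v)\ne0$. Unless $\zeta_2$ is close to $\pa_2\phi_\pr(v)$, an integration by parts in $x_2$ gives $O(|t|^{-1})$. If it is close, we apply stationary phase in $x_2$. Up to an error $O(|t|^{-1})$, this leaves $|t|^{-1/2}$ times an integral in $x_1$ with phase $t(\Psi_\ell-\zeta_1x_1)$. Here the critical value $\Psi_\ell$ tends to
\[
-c\,\zeta_2x_1^m-\frac{\zeta_2^2}{4b\,x_1^j},
\]
whose derivative of order $m+j$ in $x_1$ does not vanish. Lemma \ref{corput}(a) now gives \eqref{decay}, because $\frac12+\frac1{m+j}\ge\frac12+\frac1{2m}\ge\frac1d$.
\end{proof}

Sections \ref{small}--\ref{large} are devoted to the complementary region.

\begin{prop}\label{near}
There is an $\ve>0$ such that $\limsup_{\ell\to0}R_q(\phi,D_\ell)<\infty$, where
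\[
D_\ell:=\{x:\ \ell\le x_1\le2\ell,\ |x_2-cx_1^m|\le\ve\ell^m\}.
\]
\end{prop}

Let us deduce the sufficiency part of Theorem \ref{main}. Put
\[
V_\ell:=\{|x_1|\le\ell,\ |x_2|\le(|c|+1)\ell^m\},\qquad A_\ell:=V_{2\ell}\setminus V_\ell=T_\ell A_1 .
\]
Proposition \ref{near} applies to $\phi$ and to $\phi(-x_1,x_2)$. The rest of $A_\ell$ is handled by Proposition \ref{outside}, compactness and \eqref{top}. Hence $R_q(\phi,A_\ell)\lesssim1$ for all $\ell\le\ell_0$, say.

Now split $A_\ell$ into the part where $\ell<|x_1|\le2\ell$ and the rest, on which $\ell^m<|x_2|/(|c|+1)\le(2\ell)^m$. Apply the Littlewood--Paley inequality in $\xi_1$ to the first parts and in $\xi_2$ to the second. Since $q\ge2$, the extension operator $E$ of the graph of $\phi$ satisfies
\[
\|Eg\|_q^2\lesssim\sum_{\ell=2^{-i}\ell_0,\ i\ge0}R_q(\phi,A_\ell)^{2/q}\,\|g1_{A_\ell}\|_2^2\lesssim\|g\|_2^2,\qquad g\in L^2(V_{2\ell_0}),
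\]
as required.

\section{The case when $\hl(\phi)<2$}\label{small}

Here $B=2$, and $q\ge14/3$ by \eqref{Bd}. With $y=x_2-cx_1^m$, formula \eqref{AD} gives
\[
\pa_2^2\phi_\pr=2b\,x_1^j,\qquad\det D^2\phi_\pr=-4b^2c\,m(m-1)\,x_1^{2j+m-2}\,y+O(y^2).
\]
By the implicit function theorem there are $\ve_0\in(0,1)$ and, for small $\ell$, functions $\ga_\ell\to cx_1^m$ such that
\begin{equation}\label{hessian}
|\pa_2^2\vp_\ell(x)|\sim1,\qquad|\det D^2\vp_\ell(x)|\sim|x_2-\ga_\ell(x_1)|
\end{equation}
whenever $1/2\le x_1\le3$ and $|x_2-\ga_\ell(x_1)|\le2\ve_0$. For $w\le\ve_0$ put
\[
S_w:=\{x:\ 1\le x_1\le2,\ w/2<|x_2-\ga_\ell(x_1)|\le w\}.
\]
Lemma \ref{strip}, with $\delta=1$, shows that $R_6(\vp_\ell,S_w)\lesssim w$. We combine this with the following bound.

\begin{lemma}\label{L4}
We have $R_4(\vp_\ell,S_w)\lesssim w^{-1/2}$.
\end{lemma}

By \eqref{holder} the two bounds give
\[
R_s(\vp_\ell,S_w)\lesssim w^{\frac34(s-\frac{14}3)},\qquad4\le s\le6 .
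\]
By Lemma \ref{sum}(b), $R_{14/3}(\vp_\ell,\bigcup_wS_w)\lesssim1$, where $w=2^{-i}\ve_0$, $i\ge0$. In view of \eqref{top}, this proves Proposition \ref{near} for $d<2$, with $\ve=\ve_0/2$.

\begin{proof}[Proof of Lemma \ref{L4}]
{\bf Step 1: Reduction to parallelograms.} We use the argument of Fefferman and C\'ordoba \cite{fefferman,cordoba}. Cut $[1,2]$ into intervals of length $\sim w^{1/2}$. Let $S^i$ be the corresponding parts of $S_w$, and put $g_i:=g1_{S^i}$.

The sets $S^i+S^k$ have bounded overlap. Indeed, if $z$ is the sum of two points of $S_w$ with first coordinates $z_1/2\pm u$, $u\ge0$, then
\[
H(u):=\ga_\ell(z_1/2+u)+\ga_\ell(z_1/2-u)=z_2+O(w).
\]
Since $H'(0)=0$ and $|H''|\sim1$, this determines $u$ up to $O(w^{1/2})$. Let $E$ be the extension operator of the graph of $\vp_\ell$. Plancherel's theorem in $(\xi_1,\xi_2)$ gives
\[
\|Eg\|_4^4\lesssim\sum_{i,k}\|Eg_i\,Eg_k\|_2^2\le\Big(\sum_i\|Eg_i\|_4^2\Big)^2 .
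\]
So it is enough to estimate each $S^i$.

Put $\tau:=\ve_1w^{1/2}$, with a small constant $\ve_1$ to be chosen in Step 2. Each $S^i$ is covered by $O(1)$ parallelograms of the form
\[
\{z+(x,\ga_\ell'(z_1)x+y):\ |x|\le\tau,\ |y|\le\tau^2\},\qquad z\in S_w .
\]
Fix one of them, and let $\Phi(x,y)$ be the function $\vp_\ell$ in these coordinates. On a fixed neighborhood of the origin, its derivatives are uniformly bounded and $|\Phi_{yy}|\sim1$. Let $\chi\in C_0^\infty(-2,2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. By Lemma \ref{TT} it remains to prove that
\begin{equation}\label{dispersive}
\Big|\int_{-\tau}^\tau\int e^{it(\Phi(x,y)-\zeta_1x-\zeta_2y)}\chi(y/\tau^2)\,dy\,dx\Big|\lesssim\frac1{\tau|t|}.
\end{equation}

\smallskip
{\bf Step 2: Proof of \eqref{dispersive}.} We may assume that $t>0$. Since the integral is $O(\tau^3)$, we may also assume that $\la:=t\tau^4\ge1$. Put $L(x):=\Phi_y(0)+\Phi_{xy}(0)x-\zeta_2$. On the support of the integrand, $|\Phi_y-\zeta_2-L(x)|\le C_0\tau^2$ with a fixed $C_0\ge1$. Let $I$ be the interval
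\[
I:=\{x:\ |x|\le\tau,\ |L(x)|\le2C_0\tau^2\}.
\]
For $x\notin I$ the inner integral is $O(1/(t\tau^2))$, by Lemma \ref{corput}(a) with $k=1$. These $x$ thus contribute $O(1/(t\tau))$.

For $x\in I$ the equation $\Phi_y(x,Y)=\zeta_2$ has a unique small solution $Y(x)$. It satisfies $|Y|\le C_1\tau^2$, where $C_1$ does not depend on $\ve_1$. Put $\Psi(x):=\Phi(x,Y(x))-\zeta_2Y(x)$. Between the origin and $(x,Y(x))$ the quantity $x_2-\ga_\ell(x_1)$ changes by $O(\ve_1^2w)$. If $\ve_1$ is small, \eqref{hessian} therefore gives
\begin{equation}\label{Psi}
|\Psi''(x)|=\Big|\frac{\det D^2\Phi}{\Phi_{yy}}(x,Y(x))\Big|\gtrsim\tau^2 .
\end{equation}
Also $|Y'|=|\Phi_{xy}/\Phi_{yy}|\lesssim|L'|+\tau$ and $|L'|\,|I|\le4C_0\tau^2$. Hence $Y/\tau^2$ has total variation $O(1)$ on $I$.

After the substitution $y=Y(x)+\tau^2u$, the inner integral becomes
\[
\tau^2e^{it(\Psi(x)-\zeta_1x)}\,W(x,Y(x)/\tau^2),\qquad W(x,v):=\int e^{i\la u^2\beta(x,v,u)}\chi(v+u)\,du,
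\]
where $\beta(x,v,u):=\int_0^1(1-\theta)\,\Phi_{yy}(x,\tau^2(v+\theta u))\,d\theta$. For $|v|\le C_1$ we have
\[
|W|+|\pa_xW|+|\pa_vW|\lesssim\la^{-1/2}.
\]
For $W$ this is Lemma \ref{corput}(a), since $|\pa_u^2(u^2\beta)|\sim1$. Differentiation in $x$ or $v$ produces a factor $\la u^2$. One integration by parts removes it, because $\pa_u(u^2\beta)$ is $u$ times a smooth function of size $\sim1$.

The amplitude $W(x,Y(x)/\tau^2)$ thus has size and total variation $O(\la^{-1/2})$ on $I$. By \eqref{Psi} and Lemma \ref{corput}(a), the contribution of $I$ is
\[
O\big(\tau^2\la^{-1/2}(t\tau^2)^{-1/2}\big)=O(1/(t\tau)).\qedhere
\]
\end{proof}

\section{The case when $\hl(\phi)\ge2$: The choice of a curve}\label{prep}

Now $B\ge3$. If $B=3$, then $\pa_2^2\phi_\pr$ vanishes simply along $x_2=cx_1^m$, $x_1>0$. So there are $\ga_\ell\to cx_1^m$ such that $|\pa_2^2\vp_\ell(x,\ga_\ell(x)+y)|\gtrsim|y|$ for $1\le x\le2$, $|y|\le\ve_0$ and small $\ell$. Proposition \ref{fold}, with $n=3$ and $\delta=1$, bounds $R_6$ on this strip. Since $q\ge6$, Proposition \ref{near} follows from \eqref{top}.

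From now on we assume that $B\ge4$. Then \eqref{Bd} gives
\begin{equation}\label{room}
q>B+2\ge6 .
\end{equation}

Call a smooth real function $\ga$ {\it admissible} if $\ga(x)=cx^m+O(x^{m+1})$. In that case $\phi^\ga_{[m]}=y^BQ(x,cx^m+y)$. So, among the points of $\T(\phi^\ga)$ on the supporting line $t_1+mt_2=(m+1)d$, the lowest has height $B$. For $a>m$, every point of $\T(\phi^\ga)$ with $\al_2>B$ has a larger value of $\al_1+a\al_2$ than this point. Therefore
\begin{equation}\label{degree}
\deg_y\phi^\ga_{[a]}\le B,\qquad\deg_y(\pa_y^2\phi^\ga)_{[a]}\le B-2\qquad(a>m).
\end{equation}

We first show that no admissible function gives a larger value in \eqref{hr} than $\psi$ does. In \cite{IM1} a statement of this kind is deduced from the restriction theorem; here we need a direct proof.

\begin{lemma}\label{knapp}
If $\ga$ is admissible, then $\nu_{\phi^\ga}(a)+m+1\le\frac q2(1+a)$ for all $a\ge m$.
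\end{lemma}

\begin{proof}
The quotient $\nu_{\phi^\psi}(a)/(1+a)$ is at most $d$ for $a\le m$, by \eqref{shear}, and at most $q/2$ for $a\ge m$, by \eqref{hr}. Since its supremum is $h$, we have $h\le q/2$.

If $\ga-\psi$ is flat, the lemma follows from \eqref{hr}. Otherwise $\ga-\psi=bx^e+O(x^{e+1})$ with $b\ne0$ and $e>m$. By \eqref{shear}, $\nu_{\phi^\ga}=\nu_{\phi^\psi}$ on $(0,e]$, so the claim holds for $a\le e$. Moreover, the right derivative of $\nu_{\phi^\ga}$ at $e$ is the order $M$ to which $\phi^\psi_{[e]}(1,\cdot)$ vanishes at $b$. By concavity it suffices to show that $M\le h$.

Suppose that $M>h$. Then $\phi^\psi_{[e]}(1,\cdot)$ has degree greater than $h$. By \eqref{degree} and \eqref{Bd}, it vanishes at $0$ to order at most $B-M<h$. So the corresponding edge of $\N(\phi^\psi)$ crosses the line $t_2=h$, and it must do so at the boundary point $(h,h)$. Hence $\nu_{\phi^\ga}(e)=\nu_{\phi^\psi}(e)=h(1+e)$. For $a$ slightly larger than $e$ we get $\nu_{\phi^\ga}(a)>h(1+a)$. Thus $d(\phi^\ga)>h$, contrary to the definition of $h$.
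\end{proof}

Next we choose $\ga$ by running a version of Varchenko's algorithm \cite{varchenko,IM-ada} on $\pa_2^2\phi$.

\begin{lemma}\label{curve}
There is an admissible $\ga$ such that, for every $a>m$, each non-zero real root of $(\pa_y^2\phi^\ga)_{[a]}(1,\cdot)$ has multiplicity at most $(B-2)/2$.
\end{lemma}

\begin{proof}
Given an admissible $\ga$, call $a>m$ {\it bad} if $P:=(\pa_y^2\phi^\ga)_{[a]}(1,\cdot)$ has a real root $b\ne0$ of multiplicity greater than $(B-2)/2$. A bad $a$ corresponds to a compact edge of $\N(\pa_y^2\phi^\ga)$, so there are only finitely many. By \eqref{degree}, no other complex root of $P$ has the same multiplicity as $b$. On the other hand, $P(e^{2\pi ia}y)$ is a constant multiple of $P(y)$, since the exponents $\al_1$ are integers. Hence $e^{2\pi ia}b=b$, and $a$ is an integer.

Start with $\ga=cx^m$. If there is a bad exponent, take the smallest one, $a$, and replace $\ga$ by $\ga+bx^a$. By \eqref{shear}, applied to $F=\pa_2^2\phi$, the new function has no bad exponent in $(m,a]$. Repeat this step. If the process stops, we are done. Otherwise it produces a formal power series, which by Borel's theorem is the Taylor series of a smooth function $\ga$. By \eqref{shear}, this $\ga$ has no bad exponent.
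\end{proof}

\section{Restriction estimates near the principal root when $B\ge4$}\label{large}

Fix $\ga$ as in Lemma \ref{curve}, and write $\nu:=\nu_{\phi^\ga}=\min\{\nu_1,\nu_2\}$, where
\[
\nu_1(a):=\min_{\al\in\T(\phi^\ga),\ \al_2\le1}(\al_1+a\al_2),\qquad
\nu_2(a):=\min_{\al\in\T(\phi^\ga),\ \al_2\ge2}(\al_1+a\al_2).
\]
We put $\nu_1:=\infty$ if the first set is empty. We have $\nu_1(m)>\nu_2(m)=(m+1)d$. For $a>m$ the slopes of $\nu_2$ lie in $[2,B]$, by \eqref{degree}, and those of a finite $\nu_1$ lie in $[0,1]$. So there is an $a_0\in(m,\infty]$ such that
\[
\nu(a)=\nu_2(a)\quad(m\le a\le a_0),\qquad\nu(a)=\nu_1(a)\quad(a\ge a_0),
\]
and $a_0=\infty$ exactly when $\nu_1=\infty$.

Let $N>m$ be a large number, which will be fixed in Subsection \ref{core}. We cover $D_\ell$ by the central strip
\[
H_\ell:=\{\ell\le x_1\le2\ell,\ |x_2-\ga(x_1)|\le\ell^N\}
\]
and by the dyadic strips
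\[
D_{\ell,w}:=\{\ell\le x_1\le2\ell,\ w/2<|x_2-\ga(x_1)|\le w\},\qquad w\ge\ell^N .
\]
We always write $w=\ell^a$. For a given exponent $\beta$ consider the rescaled surface
\[
\Gamma^\beta_{\ell,w}(x,y):=\big(x,\ \ell^{-m}\ga(\ell x)+\ell^{-m}wy,\ \ell^{-\beta}\phi^\ga(\ell x,wy)\big).
\]
It has the form \eqref{ribbon}, and $\ell^{-m}\ga(\ell x)\to cx^m$ as $\ell\to0$. With $K:=[1,2]\times\{1/2\le|y|\le1\}$, formula \eqref{scaling} reads
\begin{equation}\label{rescale}
R_s(\phi,D_{\ell,w})=(\ell w)^{s/2}\,\ell^{-m-1-\beta}\,R_s(\Gamma^\beta_{\ell,w},K).
\end{equation}
Lemma \ref{knapp} says that
\begin{equation}\label{knapp2}
\ell^{-m-1-\nu(a)}\le(\ell w)^{-q/2}\qquad(a\ge m).
\end{equation}

\subsection{The dyadic strips}

\begin{lemma}\label{pieces}
Given $N$, there is an $\ve_0\in(0,1)$ such that the following hold for $\ell\le\ve_0$ and $\ell^N\le w\le\ve_0\ell^m$.
\begin{itemize}
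\item[(a)] $R_{B+2}(\Gamma^{\nu_2(a)}_{\ell,w},K)\lesssim1$.
\item[(b)] $R_{15}(\Gamma^{\nu_1(a)}_{\ell,w},K)\lesssim1$, provided that $a_0<\infty$ and $w\le\ve_0\ell^{a_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that one of the statements fails. Then the quantity in question tends to infinity along a sequence with $\ell_i\to0$, $w_i=\ell_i^{a_i}\ge\ell_i^N$ and $w_i\ell_i^{-m}\to0$ $(i\ge1)$. In case (b) we also have $w_i\ell_i^{-a_0}\to0$. Let $\Gamma_i$ be the corresponding surfaces, and $\Phi_i$ their third components. We shall bound the quantity along a subsequence. The normalizing exponents $\beta$ are bounded, so a Taylor remainder of $\phi^\ga$ of high enough order contributes to $\Phi_i$ a term which tends to $0$. Thus only finitely many Taylor terms matter.

(a) In $\Phi_i$, a Taylor term of $\phi^\ga$ with $\al_2\ge2$ carries the factor $\ell_i^{\al_1+a_i\al_2-\nu_2(a_i)}$, and the largest of these factors is $1$. Pass to a subsequence such that $a_i\to\bar a\in[m,N]$ and $\la_i:=w_i\ell_i^{-\bar a}\to\la\in[0,\infty]$. Only the terms with $\al_1+\bar a\al_2=\nu_2(\bar a)$ can survive in $\pa_y^2\Phi_i$, and their factors are proportional to $\la_i^{\al_2}$. Hence $\pa_y^2\Phi_i\to P$, where $P$ is as follows.
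\begin{itemize}
\item If $\la=0$ or $\la=\infty$, then $P$ is a non-zero monomial.
\item Otherwise $P$ is a non-zero multiple of $(\pa_y^2\phi^\ga)_{[\bar a]}(x,\la y)$. In this case $\bar a>m$, because $w_i\ell_i^{-m}\to0$.
\end{itemize}
By Lemma \ref{curve} and homogeneity, $P$ vanishes in $y$ to order at most $(B-2)/2$ at each point of $K$. So Corollary \ref{stable} applies at each such point, with $\max\{6,2n\}\le B+2$. Since $K$ is compact, $\limsup_iR_{B+2}(\Gamma_i,K)<\infty$.

(b) The terms with $\al_2\ge2$ now carry factors at most $\ell_i^{\nu_2(a_i)-\nu_1(a_i)}\le\ell_i^{a_i-a_0}\to0$. Along a subsequence, therefore,
\[
\Gamma_i\to\Gamma_\infty(x,y):=(x,\ cx^m,\ b_0x^{n_0}+b_1x^{n_1}y),
\]
where $(b_0,b_1)\ne(0,0)$, and $n_0\ge\nu_1(m)>m$ if $b_0\ne0$.

Let $\omega\in\R^3$ be a unit vector. We claim that at each point with $x>0$, some derivative of $\omega\cdot\Gamma_\infty$ of order $1$, $2$ or $3$ is non-zero. This is clear if $\omega_3=0$. If $\omega_3b_1\ne0$, we take $\pa_y$. If $b_1=0$, it holds because the curve $(x,cx^m,b_0x^{n_0})$ has non-vanishing torsion.

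Take a smooth cut-off function $\chi\ge0$ which equals $1$ on $K$ and has compact support in $\{x>0\}$. Let $\mu_i$ be the image of $\chi\,dx\,dy$ under $\Gamma_i$. By compactness, a partition of unity and Lemma \ref{corput}(b), we have $|\widehat{\mu_i}(\xi)|\lesssim(1+|\xi|)^{-1/3}$ uniformly for large $i$. The first component of $\Gamma_i$ is $x$, so a ball of radius $r$ has $\mu_i$-measure $O(r)$. Lemma \ref{tomaslemma} now gives $\limsup_iR_{15}(\Gamma_i,K)<\infty$.
\end{proof}

\begin{prop}\label{dyadic}
For $\ell$ and $w$ as in Lemma \ref{pieces}, and for each $s$ in a fixed neighborhood of $q$,
\[
R_s(\phi,D_{\ell,w})\lesssim(\ell w)^{(s-q)/2}.
\]
\end{prop}

\begin{proof}
{\bf 1. Case: $a_0=\infty$ or $w>\ve_0\ell^{a_0}$.} Then $\ell^{-\nu_2(a)}\le\ve_0^{-B}\ell^{-\nu(a)}$. By \eqref{room} we may assume that $s\ge B+2$. The claim follows from Lemma \ref{pieces}(a), \eqref{rescale} and \eqref{knapp2}.

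\smallskip
{\bf 2. Case: $w\le\ve_0\ell^{a_0}$.} Then $\nu(a)=\nu_1(a)$. If $q>15$, we argue as before with Lemma \ref{pieces}(b). So let $q\le15$, which forces $B\le9$. Put
\[
\theta:=\max\Big\{0,\ \frac{15-s}{13-B}\Big\}\in[0,1].
\]
For $s\le15$ we then have $s=\theta(B+2)+(1-\theta)15$. The two parts of Lemma \ref{pieces}, together with \eqref{rescale} and \eqref{holder}, give
\[
R_s(\phi,D_{\ell,w})\lesssim(\ell w)^{s/2}\,\ell^{-m-1-\beta(a)},\qquad\beta:=\theta\nu_2+(1-\theta)\nu_1 .
\]
It remains to check that $\beta(a)+m+1\le\frac q2(1+a)$ for $a\ge a_0$. At $a=a_0$ this is Lemma \ref{knapp}. The slopes of $\beta$ are at most $1+\theta(B-1)$, so we only need $\theta(B-1)\le q/2-1$. For $s=q$, \eqref{Bd} gives
\[
\theta(B-1)\le\frac{(13-4B/3)(B-1)}{13-B}<\frac{2B}3\le\frac q2-1 .
\]
The middle inequality is equivalent to $2B^2-17B+39>0$, which holds for all real $B$. As it is strict, the required bound persists for $s$ near $q$.
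\end{proof}

We apply Lemma \ref{sum}(b) to the strips with $w=2^i\ell^N\le\ve_0\ell^m$, $i\ge1$, and obtain
\begin{equation}\label{summed}
R_q\Big(\phi,\bigcup_wD_{\ell,w}\Big)\lesssim1 .
\end{equation}

\subsection{The central strip}\label{core}

We show that $R_q(\phi,H_\ell)\lesssim1$ for small $\ell$, if $N$ is large enough.

\smallskip
{\bf 1. Case: $a_0=\infty$.} The lowest vertex $(k,n)$ of $\N(\phi^\ga)$ then has $n\ge2$. Letting $a\to\infty$ in Lemma \ref{knapp}, we see that $2n\le q$. Choose $N$ so large that $\phi^\ga_{[N]}$ is the monomial $bx^ky^n$, and put $w=\ell^N$. The third component of $\Gamma^{\nu(N)}_{\ell,w}$ tends to this monomial as $\ell\to0$. So, along any sequence $\ell\to0$, Corollary \ref{stable} applies with $s=q$ at every point of $K':=[1,2]\times[-1,1]$. By compactness, \eqref{scaling} and \eqref{knapp2},
\[
R_q(\phi,H_\ell)=(\ell w)^{q/2}\,\ell^{-m-1-\nu(N)}\,R_q(\Gamma^{\nu(N)}_{\ell,w},K')\lesssim1 .
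\]
This is the situation in which \cite{IM1} appeals to Condition (R). Corollary \ref{stable} needs no factorization of $\phi$.

\smallskip
{\bf 2. Case: $a_0<\infty$.} Then $\phi$ and $\pa_2\phi$ are not both flat at $0$ along the curve $(x,\ga(x))$. Since $\phi$ and $\nabla\phi$ vanish at $0$, integration along the curve shows that $D^2\phi$ is not flat along it either. So there are a unit vector $\omega$ and an integer $k\ge0$, both independent of $N$, such that
\[
|(\pa_\omega^2\phi)(x,\ga(x))|\gtrsim x^k\qquad\text{for small }x>0 .
\]
For $N\ge k+1$ we can cover $H_\ell$ by $O(\ell^{-k})$ discs of radius $2\ell^{k+1}$, centered at points of the curve with $\ell\le x\le2\ell$. On each disc $|\pa_\omega^2\phi|\gtrsim\ell^k$, so that $R_6\lesssim\ell^{-k}$ there by \eqref{slice}. The triangle inequality gives $R_6(\phi,H_\ell)\lesssim\ell^{-7k}$. By \eqref{holder},
\[
R_q(\phi,H_\ell)\lesssim\ell^{N(q-6)/2-7k}.
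\]
Since $q>6$, this is bounded if $N$ is large.

\medskip
We fix such an $N$, and then $\ve_0$ as in Lemma \ref{pieces}. Since $\ga(x)-cx^m=O(x^{m+1})$, for small $\ell$ the set $H_\ell$ and the strips in \eqref{summed} cover $D_\ell$, with $\ve=\ve_0/4$. This completes the proof of Proposition \ref{near}, and hence of the sufficiency part of Theorem \ref{main}.

\section{Necessity of the condition on $p$}\label{necessary}

For completeness we recall the Knapp examples of \cite{IM1}. Suppose that \eqref{rest} holds and that $\rho(0)\ne0$. Fix $a\ge m$ and put $\beta:=\nu_{\phi^\psi}(a)$. On the set
\[
\{|x_1|\le\ell,\ |x_2-\psi(x_1)|\le\ell^a\},
\]
which has measure $4\ell^{1+a}$, we have $|x_2|\lesssim\ell^m$ and $|\phi(x)|\lesssim\ell^\beta$. Choose $\chi\in C_0^\infty(\R^3)$ equal to $1$ on a large ball, and define $f$ by $\widehat f(x)=\chi(x_1/\ell,x_2/\ell^m,x_3/\ell^\beta)$. Then \eqref{rest} gives
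\[
\ell^{(1+a)/2}\lesssim\ell^{(1+m+\beta)/p'}\qquad\text{as }\ell\to0 .
\]
Hence $p'\ge2(\beta+m+1)/(1+a)$ for every $a\ge m$. By \eqref{hr} this means that $p'\ge q$, and Theorem \ref{main} is proved.

\end{document}
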